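# Unit conormals of families of knots and links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the unit conormal construction in families. For a non-split link in $\mathbb R^3$, in $S^3$ or in a closed orientable aspherical 3-manifold, the map from the space of links to the space of Legendrian surfaces is injective on all homotopy groups of positive degree. A loop of arbitrary links in $\mathbb R^3$ is determined up to homotopy by the sutured conormal of its trace. Hence all motion groups, including the loop braid groups, embed in fundamental groups of spaces of Legendrians. For long knots, and for tangles in irreducible 3-manifolds, each component of the smooth space is a homotopy retract of the Legendrian one. The proofs use microlocal sheaves, together with a Stiefel–Whitney class which detects the full rotation of a knot.

The unit conormal turns a link $L$ in a 3-manifold $M$ into a union of Legendrian tori $\Lambda_L\subset S^*M$. For a knot in $\mathbb R^3$, this Legendrian determines the knot up to mirror image [She19], [ENS18]. The construction applies equally well to families, which raises a second question. If a family of links can be contracted through Legendrians, can it be contracted through links?

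Dattin [Dat22] considered a version of this question one dimension lower. A braid is a loop of finite subsets of a surface, and he showed that a local 2-braid is determined by its conormal, seen as a sutured Legendrian with fixed boundary. For knots in $\mathbb R^3$ the question was raised by Okamoto and Poppr [OP26], who detected certain loops. Here we answer it positively for every knot and in every degree. We also prove the analogue of Dattin's theorem for all loops of links in $\mathbb R^3$.

### Conormal setting

**Spaces of links and of Legendrians.** Let $\mathcal K(M)$ be the space of links in $M$, and $\mathcal L(M)$ the space of closed Legendrian submanifolds of $S^*M$. Both consist of unoriented, unparametrised submanifolds, with the $C^\infty$ topology. The *conormal map* is
$$c:\mathcal K(M)\to\mathcal L(M),\qquad L\mapsto\Lambda_L .$$
A link in a closed manifold is *non-split* if its complement is irreducible. A link in $\mathbb R^3$ is non-split if it is non-split in $S^3=\mathbb R^3\cup\{\infty\}$. All knots in $\mathbb R^3$ and $S^3$ are non-split.

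**Motions and their traces.** A *motion* of $L$ is a smooth path $\gamma:\mathbb R\to\mathcal K(M)$ equal to $L$ for $|t|$ large. It sweeps out a surface $\bigcup_t\gamma(t)\times\{t\}\subset M\times\mathbb R$, whose unit conormal we denote by $\Lambda_\gamma$. This Legendrian is cylindrical at both ends, and is the completed form of a sutured conormal in the sense of [Dat22]. Two such Legendrians are *isotopic with fixed boundary* if they are related by a compactly supported Legendrian isotopy in $S^*(M\times\mathbb R)$.

### Main results

#### Families of links

**Theorem 1.** *Let $M$ be $\mathbb R^3$, $S^3$ or a closed orientable aspherical 3-manifold, and let $L\subset M$ be a non-split link. Then*
$$c_*:\pi_k(\mathcal K(M),L)\longrightarrow\pi_k(\mathcal L(M),\Lambda_L)$$
*is injective for every $k\ge1$.*

#### Invariant of motions

In degree one we prove more. The isotopy in the next statement need not pass through traces of Legendrian loops.

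**Theorem 2.** *Let $(M,L)$ be as in Theorem 1, or let $L$ be any link in $M=\mathbb R^3$. Two motions $\gamma,\gamma'$ of $L$ are homotopic if and only if $\Lambda_\gamma$ and $\Lambda_{\gamma'}$ are isotopic with fixed boundary.*

**Corollary 3.**

1. *For every link $L\subset\mathbb R^3$, the motion group $\pi_1(\mathcal K(\mathbb R^3),L)$ embeds in $\pi_1(\mathcal L(\mathbb R^3),\Lambda_L)$.*
2. *For every non-trivial knot $K\subset \mathbb R^3$, the rotation of $\Lambda_K$ by $2\pi$ about an axis has order exactly two in $\pi_1(\mathcal L(\mathbb R^3),\Lambda_K)$. It is contractible as a loop of smooth tori.*

For the unlink, the first group is the extended loop braid group. The rotation is the delicate point of Theorem 2, because it ends at the identity of $\mathbb R^3$ and so acts trivially on the knot group and on the cord algebra. We show that a contraction would produce a closed Legendrian 4-manifold which carries a simple sheaf, although its relative Stiefel–Whitney class is non-zero.

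#### Retraction for tangles

Let $M$ be a compact, connected, orientable, irreducible 3-manifold with non-empty boundary. Let $T$ be a non-empty union of disjoint properly embedded arcs. Fix a collar of $\partial M$ in which $T$ is a product. Let $\mathcal K_T$ be the component of $T$ among the tangles which agree with $T$ on the collar. Let $\mathcal L_T$ be the component of $\Lambda_T$ among the Legendrians which agree with $\Lambda_T$ over the collar. We replace both spaces by CW approximations.

**Theorem 4.** *The map $c:\mathcal K_T\to\mathcal L_T$ has a left homotopy inverse.*

For an arc in a ball, $\mathcal K_T$ is a component of the space of long knots. Thus every cohomology class of such a component, with any coefficients, extends to the space of Legendrians.

### Relation to other works

**The conormal of a knot.** Shende [She19] applied the quantisation theorem of [GKS12] to the regular representation of the knot group. He recovered the group from the units of its group ring, and read off the peripheral structure by microlocalisation. We use these three ideas, in families. See [AO26] for a related use of microlocalisation.

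**Legendrian loops.** Non-trivial loops of Legendrian knots were found by Kálmán [Kál05], and monodromy on sheaves was used by Casals and Gao [CG22]. Okamoto and Poppr computed the monodromy of conormal loops on degree zero contact homology. They obtained non-contractible, smoothly contractible loops for certain connected sums and cables. They also suggested that Shende's construction should give a monodromy on the knot group, an idea which we use in Sections 3.2 and 5.2.

**Sutured conormals.** The idea of studying a loop through the conormal of its trace comes from [Dat22]. We do not use sutured Legendrian homology.

**Spaces of knots.** The topological input is due to Waldhausen, Hatcher, Ivanov and others, and to Boyd and Bregman for split links. The asphericity of spaces of long knots is due to Hatcher [Hat99]; our topological lemmas follow the same method.

### Organisation

Section 1 recalls traces and sheaves, and Section 2 the facts we need on 3-manifolds. In Section 3 we prove Theorem 2 and Corollary 3. The proof of Theorem 1 is completed in Section 4. In Section 5 we construct the retraction, and list the cases which remain open.

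## 1. Legendrian traces and sheaves

### 1.1 Traces

Let $N$ be a manifold without boundary. Legendrians in $S^*N$ are assumed to be properly embedded. An *isotopy* is a smooth family $(\Lambda_t)_{t\in\mathbb R}$ of Legendrians which is constant for $|t|$ large, and constant over the complement of a compact subset of $N$. It is induced by a compactly supported contact isotopy. Its *trace* is the Legendrian
$$\operatorname{Tr}(\Lambda_t)=\{[x,t;\xi,-\xi(\dot x)] : [x;\xi]\in\Lambda_t\}\subset S^*(N\times\mathbb R).$$
Here $\dot x$ is the velocity of the base point for some parametrisation of the family. The number $\xi(\dot x)$ does not depend on this choice.

The trace of a family of conormals $\Lambda_{\Sigma_t}$ is the conormal of $\bigcup_t\Sigma_t\times\{t\}$. A homotopy of isotopies, with fixed ends, induces an isotopy of their traces.

### 1.2 Sheaves

Let $D_\Lambda(N)$ be the bounded derived category of sheaves of abelian groups on $N$ whose microsupport in $S^*N$ lies in $\Lambda$. Stalks may have infinite rank. The integer coefficients matter in (S4). We use the following facts.

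**(S1)** For a closed submanifold $\Sigma\subset N$, a complex lies in $D_{\Lambda_\Sigma}(N)$ if and only if its cohomology sheaves are locally constant on $\Sigma$ and on $N\setminus\Sigma$ [KS90, Prop. 8.4.1].

**(S2)** For an isotopy $(\Lambda_t)$ and any $t_0$, restriction to $N\times\{t_0\}$ is an equivalence
$$D_{\operatorname{Tr}(\Lambda_t)}(N\times\mathbb R)\longrightarrow D_{\Lambda_{t_0}}(N)$$
[GKS12, Prop. 3.12]. We call the inverse functor *extension*. The extension of a local system on $N$ is its pull-back. If the isotopy is constant over an open set $O$, then every extension is, over $O\times\mathbb R$, a pull-back from $O$ [KS90, Prop. 5.4.5].

**(S3)** For $F,G\in D_\Lambda(N)$, the complex $\mu hom(F,G)$ defines, away from the zero section, a complex on $\Lambda$ with locally constant cohomology [KS90, Cor. 5.4.10 and 6.4.3]. Its construction is local in $N$.

**(S4)** An object of $D_\Lambda(N)$ has a microlocal type, defined up to shift and locally constant on $\Lambda$. It is *simple* where this type is $\mathbb Z$ [KS90, §7.5]. If some object is simple along a component $Y$ of $\Lambda$, then the Maslov class and the relative second Stiefel–Whitney class of $Y$ vanish [Gui12, §11], [Gui23, Part 10]. When $N$ and $Y$ are orientable, the second condition says that $w_2(Y)$ is the pull-back of $w_2(N)$.

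We write $j_!$ for extension by zero from the complement of a closed submanifold. The next computation is essentially in [She19].

**Lemma 1.1.** *Let $\Sigma\subset N$ have codimension two, and let $V$ be a local system on $N\setminus\Sigma$. Then $j_!\mathbb Z$ is simple along $\Lambda_\Sigma$, and*
$$\mu hom(j_!\mathbb Z,j_!V)|_{\Lambda_\Sigma}\simeq e^*V,$$
*where $e:\Lambda_\Sigma\to N\setminus\Sigma$ pushes $[x;\xi]$ off $\Sigma$ in the direction $-\xi$.*

*Proof.* The triangle $j_!\mathbb Z\to\mathbb Z_N\to\mathbb Z_\Sigma$ identifies $j_!\mathbb Z$ with $\mathbb Z_\Sigma[-1]$ away from the zero section. So $j_!\mathbb Z$ is simple, and the complex in question is $\mu_\Sigma(j_!V)[1]$ [KS90, Prop. 4.4.3]. Since $j_!V$ vanishes on $\Sigma$, the stalk of this complex at $[x;\xi]$ is the cohomology of $V$ on a small half-ball $\{\xi<0\}$. This half-ball is contractible and disjoint from $\Sigma$. ∎

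## 2. Diffeomorphisms of 3-manifolds

All diffeomorphisms preserve orientation. A space is *homotopy discrete* if its homotopy groups vanish in positive degrees.

### 2.1 Classical results

**Theorem 2.1** ([Wal68], [Hem76, Thm 13.6], [Hat76], [Iva76], [Hat83]). *Let $X$ be a compact, connected, orientable, irreducible 3-manifold with non-empty boundary. Then $X$ is aspherical, and the following hold.*

1. *The group $\operatorname{Diff}(X\operatorname{rel}\partial X)$ is homotopy discrete.*
2. *An element of this group which fixes the homotopy class of every path with ends on $\partial X$ is isotopic to the identity rel $\partial X$.*
3. *A homotopy equivalence $X\to X$ which restricts to a diffeomorphism of $\partial X$ is homotopic rel $\partial X$ to a diffeomorphism.*

**Theorem 2.2.** *The inclusions $SO(4)\subset\operatorname{Diff}(S^3)$ and $SO(3)\subset\operatorname{Diff}(S^3,\infty)$ are homotopy equivalences* [Hat83]. *If $M$ is closed, orientable and aspherical, then $\pi_k\operatorname{Diff}(M)=0$ for $k\ge2$, and evaluation at a point embeds $\pi_1\operatorname{Diff}(M)$ in $\pi_1M$* [Hat76], [Iva76], [Gab01], [MS13], [BK21].

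**Theorem 2.3** ([HS85], [Hig40]). *If $X$ is as in Theorem 2.1 and $b_1(X)>0$, then $\pi_1X$ is locally indicable. So is the group of any link in $S^3$, being a free product of such groups. A locally indicable group is torsion-free, and the units of its integral group ring are the elements $\pm g$.*

A link in $\mathbb R^3$ is a split union of non-split *pieces*. A motion acts on $\pi_1(S^3\setminus L,\infty)$ through the end of an ambient isotopy fixing $\infty$.

**Theorem 2.4** ([BB22, Thm A and its proof]). *Consider the motions of $L\subset\mathbb R^3$ which return each piece to itself. The kernel of the restriction map to the product of the motion groups of the pieces acts faithfully on $\pi_1(S^3\setminus L,\infty)$.*

This kernel is the Fouxe-Rabinovitch group.

### 2.2 Link exteriors

Let $L$ be a non-split link in a closed, connected, orientable 3-manifold $M$. Let $\nu$ be a tubular neighbourhood, and $X$ the exterior, with boundary tori $\partial_iX$. Fix $x_0$ in the interior of $X$, and set $\pi=\pi_1(X,x_0)$. As $X$ is irreducible, either it is a solid torus or all the $\partial_iX$ are incompressible.

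**Lemma 2.5.** *Let $\phi$ be a diffeomorphism of $M$ preserving $L$ and $x_0$. Assume that $\phi$ acts trivially on $\pi$, and that it induces on $\Lambda_L$ a map homotopic to the identity. Then $\phi$ is isotopic to the identity through diffeomorphisms preserving $L$ and $x_0$.*

*Proof.* The map $\phi$ preserves each component of $L$, its orientation and its framings. So we may assume that it is the identity on $\nu$. Choose paths $\delta_i$ from $x_0$ to $\partial_iX$, and let $P_i\subset\pi$ be the corresponding peripheral subgroups. The loop $g_i$ formed by $\phi(\delta_i)$ and $\delta_i$ centralises $P_i$, because $\phi$ acts trivially on $\pi$ and on $\partial_iX$.

We claim that $g_i\in P_i$. This is clear for a solid torus. Otherwise $P_i\simeq\mathbb Z^2$. Since $\pi$ has cohomological dimension at most two, the abelian group $P'=\langle P_i,g_i\rangle$ is also $\mathbb Z^2$. The associated cover $X'$ is homotopy equivalent to a torus. In it, $\partial_iX$ lifts to a boundary component representing $[P':P_i]$ times a generator of $H_2(X')$. This class is non-zero, so $X'$ has another boundary component or an end. A proper arc or ray then has intersection number one with the class, and so $P'=P_i$.

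Rotate the $i$-th component of $\nu$ along a loop in $S^1\times S^1$, and cut off this isotopy in a collar of $\partial_iX$. This preserves $L$ and $x_0$, and changes $g_i$ by any chosen element of $P_i$. So we may assume that all the $g_i$ are trivial. By Theorem 2.1(2), $\phi$ is then isotopic to the identity rel $\nu$. During this isotopy $x_0$ describes a loop, which is contractible in $X$ because $\phi(\delta_1)\simeq\delta_1$. Hence the isotopy can be deformed to one fixing $x_0$. ∎

**Lemma 2.6.** *For $p\in\Lambda_L$, the stabiliser $\mathcal H$ of $(L,p)$ in $\operatorname{Diff}(M)$ is homotopy discrete. So is the stabiliser of $(L,p,x_0)$.*

*Proof.* Suppose that $p$ lies over the first component of $L$. Restriction to $\nu$ is a fibration from $\mathcal H$ to the space of embeddings $\nu\to M$ which preserve $L$ and $p$. Its fibre is $\operatorname{Diff}(X\operatorname{rel}\partial X)$, which is homotopy discrete. By uniqueness of tubular neighbourhoods, the component of the inclusion in the base is homotopy equivalent to $\prod_{i\ge2}\partial_iX$.

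It therefore suffices to show that the connecting map
$$\bigoplus_{i\ge2}\pi_1(\partial_iX)\longrightarrow\pi_0\operatorname{Diff}(X\operatorname{rel}\partial X)$$
is injective. The image of $(v_i)$ is a product of boundary twists, and it changes a path from $\partial_1X$ to $\partial_iX$ by $v_i$. The tori are incompressible when there are at least two of them, so injectivity follows.

The second group is the fibre of the evaluation map $\mathcal H\to M\setminus L$, whose base is aspherical. ∎

## 3. An invariant of motions

Throughout this section $M$ is $S^3$ or a closed orientable aspherical manifold, and $x_0\notin L$. We treat $\mathbb R^3$ by taking $M=S^3$ and $x_0=\infty$, and requiring all links and Legendrians to stay away from $x_0$. We call this the *Euclidean case*. Outside the Euclidean case $L$ is non-split. So Theorem 2.3 always applies to $\pi=\pi_1(M\setminus L,x_0)$.

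### 3.1 Conormally trivial motions

We call a motion $\gamma$ *conormally trivial* if $\Lambda_\gamma$ is isotopic to $\Lambda_{L\times\mathbb R}$ with fixed boundary. Fix such a motion, and an isotopy $(\Theta_s)$ equal to $\Lambda_\gamma$ for $s\le0$ and to $\Lambda_{L\times\mathbb R}$ for $s\ge1$. Parametrise it by embeddings
$$\iota_s:\Lambda_L\times\mathbb R\to S^*(M\times\mathbb R)$$
which are independent of $s$ for $s\le 0$. We take them to be the standard inclusion when $s\ge1$ or $|t|\ge\tau$, for some large $\tau$.

Let $\Theta\subset S^*(M\times\mathbb R^2)$ be the trace of $(\Theta_s)$. Set
$$A=\mathbb R^2\setminus([-\tau,\tau]\times[0,1]),\qquad D=[-\tau-1,\tau+1]\times[-1,2].$$
For $b=(t,s)\in A$, put $L_b=\gamma(t)$ if $s\le0$, and $L_b=L$ otherwise. Over $M\times A$, the Legendrian $\Theta$ is the conormal of $\Sigma=\{(x,b):x\in L_b\}$.

The complement $U=(M\times A)\setminus\Sigma$ is a bundle over $A$ with fibre $M\setminus L$. Taking $b_0=(0,2)$ as base point, we get an exact sequence
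$$1\to\pi\to\pi_1U\to\mathbb Z\to1 .$$

An *ambient isotopy* for $\gamma$ is a path $\phi_t\in\operatorname{Diff}(M)$ with $\phi_t(L)=\gamma(t)$. We require it to be the identity for $t\le-\tau$, and to be a fixed map $\phi$, its *end*, for $t\ge\tau$.

**Lemma 3.1.** *The end of any ambient isotopy induces on $\Lambda_L$ a map homotopic to the identity.*

*Proof.* The maps $\phi_t$ parametrise $\Lambda_\gamma$ by $\Lambda_L\times\mathbb R$. This parametrisation is standard at the negative end, and is given by $\phi$ at the positive end. Compose it with $\iota_0^{-1}$ and project to $\Lambda_L$ to obtain the homotopy. ∎

### 3.2 The link group

**Proposition 3.2.** *There are a homomorphism $r:\pi_1U\to\pi$, equal to the identity on $\pi$, and objects $F,G\in D_\Theta(M\times\mathbb R^2)$ with the following properties.*

1. *Over $M\times A$ we have $F=j_!\mathbb Z$ and $G=j_!\,r^*\mathbb Z[\pi]$.*
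2. *The map $r$ commutes with the projections to $\pi_1M$.*
3. *In the Euclidean case, $r$ kills the loop $\{x_0\}\times\partial D$.*

*Proof.* Let $V$ be a $\mathbb Z[\pi]$-module, seen as a local system on $M\setminus L$. Pull $j_!V$ back to $M\times\mathbb R\times\{2\}$, and let $H_V\in D_\Theta(M\times\mathbb R^2)$ be its extension given by (S2). This construction is functorial in $V$.

By (S1), the cohomology sheaves of $H_V$ are locally constant on $U$ and on $\Sigma$. Every component of these sets meets the fibre over $b_0$. Hence, over $M\times A$, we have $H_V=j_!\widetilde V$ for a local system $\widetilde V$ on $U$ extending $V$. In other words, the action of $\pi$ on $V$ extends to $\pi_1U$, naturally in $V$.

Take $V=\mathbb Z[\pi]$, and set $G=H_V$. By naturality the action of $\pi_1U$ commutes with right multiplication. It is thus given by a homomorphism
$$r:\pi_1U\to\mathbb Z[\pi]^\times=\pm\pi,$$
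which is the identity on $\pi$.

The projection $\mathbb Z[\pi]\to\mathbb Z[\pi_1M]$ defines a morphism from $j_!\mathbb Z[\pi]$ to a local system on $M$. The extension of that local system is its pull-back. So the projection is $\pi_1U$-equivariant, where $\pi_1U$ acts on the target through $\pi_1M$. Evaluating at $1$, we see that $r(g)$ has positive sign and has the same image as $g$ in $\pi_1M$. This proves (2).

The same argument, applied to $j_!\mathbb Z\to\mathbb Z_M$, shows that $F=H_{\mathbb Z}$ has trivial monodromy on $U$. This completes (1). In the Euclidean case $G$ is locally constant near the contractible set $\{x_0\}\times\mathbb R^2$, which gives (3). ∎

The kernel of $r$ is infinite cyclic. It commutes with $\pi$, since both subgroups are normal and they intersect trivially. Let $z$ be its generator lying over $\partial D$.

If the end of an ambient isotopy fixes $x_0$, the isotopy has a *track* in $\pi_1U$. This is the section over $\partial D$ equal to $\phi_t(x_0)$ on the bottom side and to $x_0$ on the other sides.

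**Corollary 3.3.** *There is an ambient isotopy with track $z$, whose end acts trivially on $\pi$. In the Euclidean case it may be chosen to fix $x_0$ at all times. If $L$ is non-split, we may also require its end to be the identity.*

*Proof.* Represent $z$ by a path $x(t)\in M\setminus\gamma(t)$ over the bottom side of $D$, equal to $x_0$ for $|t|\ge\tau$. In the Euclidean case take the constant path, by Proposition 3.2(3). Extend the isotopy $\gamma(t)\cup\{x(t)\}$ to $M$. The end acts on $\pi$ as conjugation by $z^{\pm1}$, hence trivially.

If $L$ is non-split, Lemmas 3.1 and 2.5 show that the end is isotopic to the identity through diffeomorphisms preserving $L$ and $x_0$. Composing on the right with a suitable path of such diffeomorphisms makes the end trivial. It changes neither $\gamma$ nor the track. ∎

### 3.3 The full rotation

**Proposition 3.4.** *Assume that $M=S^3$, and that $L$ is non-split and is not the unknot. Let $\psi_t$ be an ambient isotopy for $\gamma$ with track $z$ and with end the identity. Then the loop $\psi$ is contractible in $\operatorname{Diff}(S^3)$.*

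*Proof.* *First step: closing up.* For $b=(t,s)\in A$, put $\psi_b=\psi_t$ if $s\le0$, and $\psi_b=\mathrm{id}$ otherwise. The diffeomorphism $\Psi(x,b)=(\psi_b(x),b)$ of $M\times A$ sends $L\times A$ to $\Sigma$. It identifies $\pi_1U$ with $\pi\times\mathbb Z$. Since the track is $z$, it identifies $r$ with the first projection. Hence $\Psi^*F$ and $\Psi^*G$ are the pull-backs of the sheaves $j_!\mathbb Z$ and $j_!\mathbb Z[\pi]$ on $M$.

Write $S^2=\mathbb R^2\cup\{b_\infty\}$ and $A^+=A\cup\{b_\infty\}$, and define
$$E=(M\times\mathbb R^2)\cup_\Psi(M\times A^+).$$
This is the $S^3$-bundle over $S^2$ with clutching loop $\psi$. The Legendrians $\Theta$ and $\Lambda_{L\times A^+}$ glue to a closed Legendrian 4-manifold $\widehat\Theta\subset S^*E$.

Two complexes on two open sets can be glued along any isomorphism on the overlap. So $F$ and $G$ extend to objects $\widehat F,\widehat G\in D_{\widehat\Theta}(E)$, which over $M\times A^+$ are the pull-backs above. Each component of $\widehat\Theta$ meets the part over $A^+$. By Lemma 1.1 and (S4), $\widehat F$ is simple along all of $\widehat\Theta$.

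*Second step: the topology of the Legendrian.* Let $\Lambda_1$ be one of the tori of $\Lambda_L$, and let $Y$ be the component of $\widehat\Theta$ containing $\Lambda_1\times A^+$. Let $D'$ be the closure of $S^2\setminus D$. The maps $\iota_s$ identify the part of $Y$ over $D$ with $\Lambda_1\times D$, though not necessarily fibrewise. Thus
$$Y=(\Lambda_1\times D)\cup_g(\Lambda_1\times D'),$$
where $g$ is a homeomorphism of $\Lambda_1\times\partial D$ equal to the identity away from the bottom side of $D$.

On fundamental groups, $g$ fixes $\pi_1\Lambda_1$ and sends the class $\kappa$ of $\{\mathrm{pt}\}\times\partial D$ to $\kappa+v$, for some $v\in\pi_1\Lambda_1$. The class $\kappa$ dies on both sides of the gluing, so $v$ is trivial in $\pi_1Y$.

By (S3), $H^0\mu hom(\widehat F,\widehat G)$ is a local system on $Y$. By Lemma 1.1, its restriction to $\Lambda_1\times\{b_\infty\}$ is the module $\mathbb Z[\pi]$, on which $\pi_1\Lambda_1$ acts as a peripheral subgroup. The boundary of the exterior is incompressible, so this action is faithful. Therefore $v=0$.

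It follows that $g$ is homotopic to the identity of the 3-torus. We get a homotopy equivalence $\Lambda_1\times S^2\to Y$ which is the inclusion on $\Lambda_1\times D'$ and sends $\Lambda_1\times D$ to the part over $D$. This has two consequences.

- By the homotopy invariance of Stiefel–Whitney classes, $Y$ is orientable and $w_2(Y)=0$.
- The image of $\{\mathrm{pt}\}\times S^2$ is a sphere in $Y$ which projects with degree one to the base $S^2$.

*Third step: the obstruction.* By (S4), the class $w_2(E)$ pulls back to $w_2(Y)=0$. The sphere just found generates $H_2(E)\simeq H_2(S^2)$, so $w_2(E)=0$.

By Theorem 2.2, $E$ is the sphere bundle of a rank four vector bundle $\eta$ over $S^2$, clutched by a loop in $SO(4)$ homotopic to $\psi$. The bundle $TE\oplus\mathbb R$ is the pull-back of $\eta\oplus TS^2$. Hence $w_2(\eta)=0$, which means that the loop is contractible. ∎

### 3.4 Proof of Theorem 2

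Homotopic motions have isotopic conormals by Section 1.1. Conversely, suppose that $\Lambda_\gamma$ and $\Lambda_{\gamma'}$ are isotopic with fixed boundary. Append the reverse of $\gamma'$ to both motions, beyond the support of the isotopy. We see that the concatenation of $\gamma$ with the reverse of $\gamma'$ is conormally trivial. So it suffices to show that a conormally trivial motion $\gamma$ is contractible.

Suppose first that $L$ is non-split. By Corollary 3.3, $\gamma(t)=\psi_t(L)$ for a loop $\psi$ of diffeomorphisms with track $z$. In the Euclidean case, $\psi$ fixes $\infty$. There are three cases.

- *$M$ is aspherical.* By Proposition 3.2(2), the loop $\psi_t(x_0)$ is contractible in $M$. So $\psi$ is contractible by Theorem 2.2.
- *$M=S^3$ and $L$ is not the unknot.* The loop $\psi$ is contractible by Proposition 3.4. In the Euclidean case it is also contractible in $\operatorname{Diff}(S^3,\infty)$, because $\pi_2S^3=0$.
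- *$M=S^3$ and $L$ is the unknot.* We may assume that $L$ is a round circle in $\mathbb R^3$. The rotation about its axis generates both $\pi_1\operatorname{Diff}(S^3)$ and $\pi_1\operatorname{Diff}(S^3,\infty)$. So $\psi$ is homotopic to a loop which preserves $L$.

In each case $\gamma$ is contractible.

Now let $L\subset\mathbb R^3$ be arbitrary. By Lemma 3.1, $\gamma$ returns each component to itself. Keeping only some components of the isotopy $\Theta_s$, we see that the restriction of $\gamma$ to each piece is conormally trivial. By the non-split case, it is contractible. By Corollary 3.3, $\gamma$ acts trivially on $\pi$. Theorem 2.4 now shows that $\gamma$ is contractible. ∎

*Proof of Corollary 3.* If $c(\gamma)$ is contractible, then $\gamma$ is conormally trivial by Section 1.1. So (1) follows from Theorem 2.

The rotation has order at most two, since it comes from $\pi_1SO(3)$. Suppose that the rotation of $\Lambda_K$ is contractible. The track of the rotation at $\infty$ is constant, so it equals $z$ by Proposition 3.2(3). Then Proposition 3.4 says that the rotation is contractible in $\operatorname{Diff}(S^3)$, which is false.

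Finally, $\Lambda_K$ is smoothly isotopic to the conormal of a round circle centred on the axis and orthogonal to it [ENS18, §1.1]. That torus is invariant under the rotation, so the loop is contractible among smooth tori. ∎

## 4. Higher homotopy groups

We now prove Theorem 1, and $M$ again denotes one of the manifolds in its statement. The case $k=1$ follows from Theorem 2 and Section 1.1, so let $k\ge2$. Consider the spaces
$$\mathcal K^\bullet=\{(L',p):p\in\Lambda_{L'}\},\qquad\mathcal L^\bullet=\{(\Lambda,p):p\in\Lambda\},$$
with their evaluation maps $\mathrm{ev}$ to $S^*M$.

**Lemma 4.1.** *For $k\ge2$, the map $\mathrm{ev}_*:\pi_k(\mathcal K^\bullet,(L,p))\to\pi_k(S^*M,p)$ is injective.*

*Proof.* Let $\mathcal D$ be $\operatorname{Diff}(M)$ if $M$ is closed, and $\operatorname{Diff}(S^3,\infty)$ if $M=\mathbb R^3$. The orbit map $\mathcal D\to\mathcal K^\bullet$ is a fibration onto a union of components. Its fibre is homotopy discrete by Lemma 2.6. Hence $\pi_k\mathcal D\simeq\pi_k\mathcal K^\bullet$.

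We apply Theorem 2.2. If $M$ is aspherical, this group vanishes. If $M=S^3$ or $\mathbb R^3$, the evaluation map is identified on $\pi_k$ with the projection
$$SO(4)\to SO(4)/SO(2)=S^*S^3\qquad\text{or}\qquad SO(3)\to SO(3)/SO(2)\simeq S^*\mathbb R^3 .$$
Both are injective on $\pi_k$, because $\pi_kSO(2)=0$. ∎

*Proof of Theorem 1.* Over the relevant components, $\mathcal L^\bullet\to\mathcal L(M)$ is a bundle with fibre $\Lambda_L$, and $\mathcal K^\bullet\to\mathcal K(M)$ is its pull-back under $c$. Since $\Lambda_L$ is a union of tori, we get a diagram with exact rows
$$\begin{array}{ccccccc}
0&\to&\pi_k\mathcal K^\bullet&\to&\pi_k\mathcal K(M)&\to&\pi_{k-1}\Lambda_L\\
&&\downarrow&&\downarrow&&\|\\
0&\to&\pi_k\mathcal L^\bullet&\to&\pi_k\mathcal L(M)&\to&\pi_{k-1}\Lambda_L .
\end{array}$$
The left vertical map is injective by Lemma 4.1, because evaluation factors through it. So the middle one is injective too. ∎

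## 5. A retraction for tangles

Let $M$ and $T$ be as in Theorem 4. Let $N$ be the interior of $M$, and $C\subset N$ the open collar. Paths are composed from right to left.

The exterior $X$ of $T$ is irreducible. Indeed, a sphere in the interior of $X$ bounds a ball in $N$, and this ball cannot contain an arc of $T$. The boundary of $X$ has a component of positive genus, so Theorem 2.3 applies to $\pi_1X$.

Each meridian has infinite order in $\pi_1X$. Otherwise it would be trivial, and Dehn's lemma would give a sphere meeting $T$ exactly once. This is impossible for a sphere which bounds a ball in $N$.

### 5.1 The space of tangles

Let $\Pi$ be the fundamental groupoid of $N\setminus T$, with objects the points of $C\setminus T$. For each arc choose a parallel path $\ell\in\Pi$, and let $\mu$ be the meridian at its starting point. Let $\Gamma$ be the group of automorphisms $\alpha$ of $\Pi$ which fix the objects and satisfy the following conditions.

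- (a) $\alpha$ fixes the classes of paths in $C\setminus T$.
- (b) For each $g\in\Pi$, the paths $\alpha(g)$ and $g$ are homotopic in $N$.
- (c) For each arc, $\alpha(\ell)\in\ell\langle\mu\rangle$.

The end of an ambient isotopy acts on $\Pi$. This defines a homomorphism $d:\pi_1\mathcal K_T\to\Gamma$.

**Lemma 5.1.** *The space $\mathcal K_T$ is aspherical, and $d$ is an isomorphism.*

*Proof.* All diffeomorphisms are taken to be the identity on the collar. The group $\operatorname{Diff}(M)$ is homotopy discrete by Theorem 2.1.

Restriction to a tubular neighbourhood $\nu$ of $T$ gives a fibration with total space $\operatorname{Diff}(M,T)$. Its fibre is $\operatorname{Diff}(X\operatorname{rel}\partial X)$. Its base is homotopy discrete, with components indexed by the number of twists along each tube. So $\operatorname{Diff}(M,T)$ is homotopy discrete as well. The orbit fibration now shows that $\mathcal K_T$ is aspherical, and that
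$$\pi_1\mathcal K_T=\ker\big(\pi_0\operatorname{Diff}(M,T)\to\pi_0\operatorname{Diff}(M)\big).$$

If $\phi\in\operatorname{Diff}(M,T)$ twists a tube $n$ times, then $\phi_*\ell=\ell\mu^n$. Suppose that $\phi$ acts trivially on $\Pi$. As $\mu$ has infinite order, all the twists vanish, and we may assume that $\phi$ is the identity on $\nu$. By Theorem 2.1(2), $\phi$ is isotopic to the identity in $\operatorname{Diff}(M,T)$. Thus $d$ is injective.

Conversely, let $\alpha\in\Gamma$. Define a diffeomorphism $\phi_0$ of the union of $\nu$ and the collar, equal to the identity on the collar and twisting the tubes as prescribed by (c). The closure of the complement of this union is a copy of $X$. By (a) and (c), the maps $\phi_0$ and $\alpha$ agree on paths in its boundary. Since $X$ is aspherical, $\phi_0$ extends over it by a homotopy equivalence inducing $\alpha$.

By Theorem 2.1(3) we may take this extension to be a diffeomorphism. We obtain $\phi\in\operatorname{Diff}(M,T)$ with $\phi_*=\alpha$. By (b), and Theorem 2.1(2) applied to $M$, it is isotopic to the identity in $\operatorname{Diff}(M)$. Thus $d$ is surjective. ∎

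### 5.2 Monodromy of a Legendrian loop

**Proposition 5.2.** *There is a homomorphism $m:\pi_1\mathcal L_T\to\Gamma$ such that $m\circ c_*=d$.*

*Proof.* Let $\mathcal A$ be the abelian category of sheaves on $N$ which are locally constant on $T$ and on $N\setminus T$. Let $\lambda$ be a loop in $\mathcal L_T$, constant for $|t|\ge\tau$. For $H\in\mathcal A$, let $\widetilde H$ be the extension along the trace of $\lambda$ which equals $H$ for $t\ll0$.

Over the open set
$$W=(C\times\mathbb R)\cup(N\times\{|t|>\tau\}),$$
the trace is the conormal of $T\times\mathbb R$. Each component of the two strata of $W$ meets the region $t<-\tau$. By (S1), $\widetilde H|_W$ is therefore concentrated in degree zero and locally constant on both strata. In particular, its restriction to a level $t>\tau$ lies in $\mathcal A$.

*Definition.* Let $g\in\Pi$ go from $x$ to $y$. Let $g^+$ be the path in $W$ which goes up along $\{x\}\times\mathbb R$, follows $g$ at a level $t>\tau$, and comes back down along $\{y\}\times\mathbb R$. Parallel transport in $\widetilde H$ along $g^+$ gives a map $H_x\to H_y$, natural in $H$.

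The functor $H\mapsto H_x$ on $\mathcal A$ is corepresented by $j_!\mathbb Z[\Pi(x,\cdot)]$. By Yoneda's lemma, our map is the action of a unique element $\alpha_\lambda(g)\in\mathbb Z[\Pi(x,y)]$. This element is multiplicative in $g$, hence invertible. By Theorem 2.3 it is a single path, up to sign.

*The three conditions.* If $H$ is a local system on $N$, then $\widetilde H$ is its pull-back, so $g^+$ acts as $g$. Apply this to the regular representation of $\pi_1N$. We find that the sign is positive and that (b) holds.

If $g$ lies in $C\setminus T$, then $g^+$ is homotopic to $g$ in $(C\setminus T)\times\mathbb R$. This gives (a).

For (c), let $x,y$ be the ends of $\ell$, and let $a,b\in C\cap T$ be the adjacent points of the arc. Every $H\in\mathcal A$ has specialisation maps $H_a\to H_x$ and $H_b\to H_y$. The paths $\ell$ and $\ell^+$ both run parallel to paths from $a$ to $b$ in $(T\times\mathbb R)\cap W$. Hence both carry the image of $H_a$ onto the image of $H_b$.

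Now choose $H$ as follows. On $N\setminus T$ it is the permutation module $\mathbb Z[\pi_1(N\setminus T,x)/\langle\mu\rangle]$. On the given arc it is $\mathbb Z$, specialising to the trivial coset, which is $\mu$-invariant. On the other arcs it is zero. Then $\ell^{-1}\alpha_\lambda(\ell)$ fixes the trivial coset, which is (c).

*Invariance.* A homotopy from $\lambda$ to $\lambda'$ gives an isotopy of traces. After increasing $\tau$, this isotopy is constant over $W$. By (S2), it carries $\widetilde H$ to an object with microsupport in the trace of $\lambda'$ and with the same restriction to $W$. That object is the extension of $H$ along $\lambda'$. As $\alpha_\lambda$ is read off over $W$, we get $\alpha_\lambda=\alpha_{\lambda'}$.

Extending first along $\lambda$ and then along $\lambda'$ shows that $\alpha_{\lambda'\lambda}=\alpha_\lambda\circ\alpha_{\lambda'}$. So $\alpha_\lambda$ is invertible, and $m(\lambda)=\alpha_\lambda^{-1}$ is a homomorphism to $\Gamma$.

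Finally, let $\lambda$ be the conormal of a loop of tangles, whose ambient isotopy has end $\phi$. Then $\widetilde H$ is locally constant on the whole complement of the surface swept out by the tangles. In that complement $g^+$ is homotopic to the path $\phi^{-1}(g)$ at the bottom level. Hence $m(\lambda)=\phi_*$. ∎

### 5.3 Proof of Theorem 4

By Lemma 5.1 and Proposition 5.2, the homomorphism $d^{-1}\circ m:\pi_1\mathcal L_T\to\pi_1\mathcal K_T$ is a left inverse of $c_*$. Since $\mathcal K_T$ is aspherical, it is induced by a map $\rho:\mathcal L_T\to\mathcal K_T$. The composite $\rho\circ c$ induces the identity on $\pi_1$. By asphericity again, it is homotopic to the identity. ∎

### 5.4 Remaining cases

For split links in $\mathbb R^3$ we have proved injectivity only on $\pi_1$. Their complements are not aspherical, and the proof of Lemma 2.6 breaks down. We have not treated reducible closed manifolds, or spherical ones other than $S^3$. We also do not know whether the conormal map of $\mathbb R^3$ is surjective on homotopy groups.

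## References

[AO26] T. Asano, Y. Okamoto, *Topological constraints on clean Lagrangian intersections via microlocal sheaf theory*, arXiv:2603.17960.

[BB22] R. Boyd, C. Bregman, *Embedding spaces of split links*, arXiv:2207.00619.

[BK21] R. Bamler, B. Kleiner, *Diffeomorphism groups of prime 3-manifolds*, arXiv:2108.03302.

[CG22] R. Casals, H. Gao, *Infinitely many Lagrangian fillings*, Ann. of Math. 195 (2022).

[Dat22] C. Dattin, *Wrapped sutured Legendrian homology and unit conormal of local 2-braids*, arXiv:2206.11582.

[ENS18] T. Ekholm, L. Ng, V. Shende, *A complete knot invariant from contact homology*, Invent. Math. 211 (2018).

[Gab01] D. Gabai, *The Smale conjecture for hyperbolic 3-manifolds*, J. Differential Geom. 58 (2001).

[GKS12] S. Guillermou, M. Kashiwara, P. Schapira, *Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems*, Duke Math. J. 161 (2012).

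[Gui12] S. Guillermou, *Quantization of conic Lagrangian submanifolds of cotangent bundles*, arXiv:1212.5818.

[Gui23] S. Guillermou, *Sheaves and symplectic geometry of cotangent bundles*, Astérisque 440 (2023).

[Hat76] A. Hatcher, *Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds*, Topology 15 (1976).

[Hat83] A. Hatcher, *A proof of the Smale conjecture*, Ann. of Math. 117 (1983).

[Hat99] A. Hatcher, *Spaces of knots*, arXiv:math/9909095.

[Hem76] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86, Princeton, 1976.

[Hig40] G. Higman, *The units of group-rings*, Proc. London Math. Soc. 46 (1940).

[HS85] J. Howie, H. Short, *The band-sum problem*, J. London Math. Soc. 31 (1985).

[Iva76] N. Ivanov, *Groups of diffeomorphisms of Waldhausen manifolds*, Zap. Nauchn. Sem. LOMI 66 (1976).

[Kál05] T. Kálmán, *Contact homology and one parameter families of Legendrian knots*, Geom. Topol. 9 (2005).

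[KS90] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[MS13] D. McCullough, T. Soma, *The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold*, J. Differential Geom. 93 (2013).

[OP26] Y. Okamoto, M. Poppr, *Non-contractible loops of Legendrian tori from families of knots*, arXiv:2602.11538.

[She19] V. Shende, *The conormal torus is a complete knot invariant*, Forum Math. Pi 7 (2019).

[Wal68] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
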